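\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\e}{\epsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Lorenz attractors for the Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

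\maketitle

\begin{abstract}
We prove that the Navier-Stokes equations with Kolmogorov's steady
sinusoidal force have chaotic invariant sets of Lorenz type, in two
and three dimensions and arbitrarily close to the onset of
instability. On a generic flat torus there is an open set of steady
forces for which a Lorenz attractor attracts an open set of initial
data, with no symmetry imposed.
\end{abstract}

\section{Introduction}

It has long been asked what a viscous incompressible fluid does once
its laminar motion has become unstable. The answer proposed by Lorenz
\cite{Lorenz} and by Ruelle and Takens \cite{RT} is that it may
settle on a strange attractor. A steady force then produces a motion
which depends sensitively on the data for all time. Kolmogorov
suggested in 1959 that the onset of turbulence be studied in the
simplest available setting, a fluid on a torus driven by a single
sinusoidal force \cite{AM}. Computations do show chaotic motion in
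this model (e.g. \cite{PSF}). The rigorous justification of such
regimes is among the problems of hydrodynamics listed by Yudovich
\cite{Y03}.

The mathematical theory has dealt with the first steps of the
transition. Meshalkin and Sinai \cite{MS} showed that the Kolmogorov
flow becomes linearly unstable at Reynolds number $\sqrt2$. Linear
instability of a steady flow implies nonlinear instability, as was
proved by Yudovich \cite{Y89} and, in every $L^p$ with $1<p<\infty$,
by Friedlander, Pavlovi\'c and Shvydkoy \cite{FPS}. Secondary steady
flows were constructed in \cite{Y65}, and time periodic solutions in
\cite{CP,AK,BBLV}. Chaos has been established for other equations or
other kinds of forcing: by Tucker \cite{Tucker} for the Lorenz model,
by Wilczak and Zgliczy\'nski \cite{WZ} for the Kuramoto-Sivashinsky
equation, by Lu, Wang and Young \cite{LWY} for periodically kicked
parabolic equations, and by Vakulenko \cite{Va} for the Boussinesq
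system with specially designed heat sources and boundary parameters.
We know of no earlier proof for the Navier-Stokes equations with a
time independent force.

In this paper we give such a proof for Kolmogorov's own force. On the
square torus the force $\sin Ny$ produces an invariant set of Lorenz
type for every large $N$, in an interval of Reynolds numbers just
above $\sqrt2$. On the cubic torus the same is true at every Reynolds
number above $\sqrt2$. On a generic flat torus a small change of the
force makes the set an attractor in the whole phase space, and this
attractor survives all further small changes. There is then an open
set of forces and of initial data for which every solution is
nonlinearly unstable in the energy norm.

The method is a reduction to a center manifold. We arrange that three
long waves, whose wave vectors add up to zero, reach the threshold of
instability together while all other modes are damped. Their
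amplitudes obey, after a rescaling, the Shimizu-Morioka equations up
to an arbitrarily small error. Formal long wave expansions about the
Kolmogorov flow are due to Nepomnyashchy \cite{Ne}, Sivashinsky
\cite{Si} and Dubrulle and Frisch \cite{DF}; we prove what we need of
them. The role of the Shimizu-Morioka system as a normal form was
explained by Shilnikov, Shilnikov and Turaev \cite{SST}, and Rucklidge
\cite{Ru} obtained it asymptotically from magnetoconvection. That it
has a Lorenz attractor is a theorem of Capi\'nski, Turaev and
Zgliczy\'nski \cite{CTZ}. Their proof is computer assisted, and it is
the only ingredient of that kind which we use.

\section{Setting and Formulation}

We study the system
\begin{equation}\label{NS}
\partial_t u+(u\cdot\nabla)u+\nabla P=\nu\Delta u+f,\qquad
\nabla\cdot u=0,
\end{equation}
with a steady force $f$ of mean zero on a flat torus of dimension
$n=2$ or $3$. A torus is described by its lattice $\Gamma\subset\R^n$
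of wave vectors, and two tori are close if their lattices have close
bases. The phase space $H$ consists of the divergence free fields in
$H^1$ with mean zero. We write $H_{\rm odd}$ for the subspace where
$u(-\bx)=-u(\bx)$. It is invariant when $f$ is odd.

Let $K\in\Gamma\setminus\{0\}$ and let $e$ be a unit vector orthogonal
to $K$. The corresponding {\it Kolmogorov flow}, its force and its
Reynolds number are
\[
U=\sin(K\cdot \bx)\,e,\qquad f_K=\nu|K|^2U,\qquad R=\frac1{\nu|K|}.
\]

The finite dimensional model will be the Shimizu-Morioka system
\begin{equation}\label{SM}
\dot\xi=\eta,\qquad \dot\eta=(1-\zeta)\xi-\beta\eta,\qquad
\dot\zeta=-\alpha\zeta+\xi^2 .
\end{equation}

\begin{theorem}[\cite{CTZ}]\label{T:CTZ}
For a nonempty open set of parameters $\alpha,\beta>0$ the system
\eqref{SM} has a Lorenz attractor.
\end{theorem}

We fix one such pair $(\alpha,\beta)$. As in \cite{CTZ}, the term
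refers to a three dimensional flow $\phi_t$ which satisfies the
conditions of the geometric model of Afraimovich, Bykov and Shilnikov.
We use the following standard properties of that model
\cite{ABS,AP}.
\begin{itemize}
\item[(L1)] There is a compact, forward invariant trapping region $D$
with $\phi_1(D)\subset\operatorname{int}D$. We write
$\cL=\bigcap_{t\ge0}\phi_t(D)$ for the attractor.
\item[(L2)] The flow on $\cL$ has positive topological entropy and
infinitely many periodic orbits. There is $c>0$ such that arbitrarily
near each point of $D$ there are points whose orbits depart from its
orbit by more than $c$.
\item[(L3)] The conditions of the model persist under perturbations
of the vector field that are small in $C^3$ near $D$.
\end{itemize}

\begin{definition}
Let $X\subset H$ be a closed invariant subspace. We say that
\eqref{NS} has a {\it Lorenz attractor in $X$} if
\begin{enumerate}
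\item[(i)] $X$ contains a three dimensional locally invariant $C^3$
manifold on which the flow has a Lorenz attractor $\cL$, with trapping
region $D$;
\item[(ii)] every solution starting in some neighborhood of $\cL$ in
$X$ is global and approaches a solution in $D$ exponentially fast.
\end{enumerate}
\end{definition}

Our first result concerns the classical problem.

\begin{theorem}\label{T:square}
Consider \eqref{NS} on $\R^n/(2\pi\Z)^n$ with the force of the
Kolmogorov flow $U=\sin(Ny)\,e_1$.
\begin{enumerate}
\item[(i)] Let $n=2$ and $\delta>0$. There are a nonempty open interval
$I\subset(\sqrt2,\sqrt2+\delta)$ and an integer $N_0$ such that, for
all $R\in I$ and $N\ge N_0$, there is a Lorenz attractor in a closed
invariant subspace of $H$.
\item[(ii)] Let $n=3$. For every $R>\sqrt2$ and all $N\geq N_0(R)$
there is a compact invariant set of smooth solutions on which the flow
is topologically conjugate to a Lorenz attractor.
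\end{enumerate}
In both cases the equations have positive topological entropy and
infinitely many periodic solutions.
\end{theorem}

The second result gives attraction in larger classes.

\begin{theorem}\label{T:generic}
Let $n=2$ or $3$ and $\delta>0$. Each of the following statements holds
on an open and dense set of flat tori, for a suitable Kolmogorov flow
and all $R$ in some open subinterval of $(\sqrt2,\sqrt2+\delta)$.
\begin{enumerate}
\item[(i)] For $f=f_K$ there is a Lorenz attractor $\cL$ in
$H_{\rm odd}$.
\item[(ii)] If $n=3$, then moreover the union of the translates of
$\cL$ by vectors orthogonal to $K$ is asymptotically stable in $H$.
\item[(iii)] There is a smooth force $f_0$ with
$\|f_0-f_K\|_\infty<\delta\|f_K\|_\infty$ such that, for every $f$ in
an $L^2$ neighborhood of $f_0$, there is a Lorenz attractor in the
whole space $H$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C:unstable}
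For each force in Theorem \ref{T:generic}(iii) there are a nonempty
open set $\mathcal U\subset H$ and $c>0$ with the following property.
Every solution $u$ starting in $\mathcal U$ is global, and for every
$m$ there are solutions $\tilde u$, with $\tilde u(0)-u(0)$
arbitrarily small in $C^m$, such that
$\sup_{t\ge0}\|\tilde u(t)-u(t)\|_{L^2}\ge c$.
\end{corollary}

We shall use the center manifold theorem in the following form; see
\cite[Ch.~6]{Henry}, \cite[Ch.~2, 3]{HI} and \cite{CLL}.

\begin{proposition}\label{P:cm}
Let a smooth steady solution of \eqref{NS} depend smoothly on finitely
many parameters, which may include the torus. Suppose that at one
parameter value the linearized operator has $0$ as a semisimple
eigenvalue, with real eigenspace $E$, and that the rest of its
spectrum lies in $\re\lambda<0$. Fix an integer $m$. For nearby
parameters the following holds in a fixed neighborhood of the steady
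solution.

There is a locally invariant $C^m$ manifold of dimension $\dim E$,
tangent to the spectral subspace that continues $E$. It inherits the
Euclidean symmetries of the problem. The reduced vector field is
$C^m$ jointly in the point and the parameters. The manifold and the
vector field change continuously in $C^m$ under $L^2$ perturbations
of $f$. The neighborhood is continuously foliated by Lipschitz graphs
over the spectral complement of $E$, each meeting the manifold once.
While they stay in the neighborhood, two solutions which start on the
same leaf at distance $d$ are at distance at most $Cde^{-ct}$.
\end{proposition}

It is enough to take $m=20$ throughout.

\section{Linear problem}

We rescale and rotate so that $K=\be=(0,1,0)$,
$U=(\sin y,0,0)$ and $\nu=1/R$. The coordinates are $\bx=(x,y,z)$, and
the rescaled lattice is called $\Lambda$. For $n=2$ the third
coordinate is to be dropped. We put $\nu_c=1/\sqrt2$. The perturbation
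of $U$ satisfies
\[
\partial_tu=Lu+\tfrac12B(u,u),\qquad
B(u,u')=-\mathbb P\nabla\cdot(u\otimes u'+u'\otimes u),
\]
where $\mathbb P$ is the Leray projector and $L=\nu\Delta+B(U,\cdot)$.

The operator $L$ preserves each {\it fiber}, by which we mean the space
of fields $e^{i\bk\cdot\bx}\Phi(y)$ with $\Phi$ of period $2\pi$. Here
$\bk=(q,p,r)$ and $|p|\le1/2$. If $q=r=0$, then $u_2=0$ and
$L=\nu\Delta$ on the fiber. Otherwise a field in the fiber is
determined by $v=u_2$ and $\varpi=\partial_zu_1-\partial_xu_3$. The
equation $\partial_tu=Lu$ implies
\begin{equation}\label{squire}
\partial_t\varpi+\sin y\,\partial_x\varpi-\nu\Delta\varpi
=-\cos y\,\partial_zv ,
\end{equation}
while $v$ obeys a closed equation. To write it, set
\[
s_n=|\bk+n\be|^2,\qquad s=s_0,\qquad a_n=1-1/s_n,\qquad b=q/2,
\]
and let $v_n$ and $w_n=s_nv_n$ be the coefficients of $v$ and
$-\Delta v$ at the wave vector $\bk+n\be$. From here on $n$ denotes
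this index, except when we name the dimension. The forced equation
$\partial_tu=Lu-\mathbb P F$ gives $\dot w=Tw-\cN$, where
\begin{align}
(Tw)_n&=-\nu s_nw_n-b(a_{n-1}w_{n-1}-a_{n+1}w_{n+1}),\label{T}\\
\cN&=\partial_y(\partial_xF_1+\partial_zF_3)
-(\partial_x^2+\partial_z^2)F_2.\label{N}
\end{align}
The eigenvalues of $L$ on the fiber are those of $T$ and those of the
homogeneous equation \eqref{squire}. The latter satisfy
$\re\lambda\le-\nu s$. We note that the matrix
$\operatorname{diag}((-1)^na_n)\,T$ is real and symmetric.

The following lemma extends the stability half of \cite{MS} to all
$p$.

\begin{lemma}\label{L:stable}
If $\nu\ge\nu_c$ and $\bk\ne0$, the spectrum of $T$ lies in
$\re\lambda<0$.
\end{lemma}

\begin{proof}
This is clear for large $\nu$. By continuity it suffices to exclude
$Tw=i\omega w$ with $\omega$ real, $w\neq0$ and $\nu\ge\nu_c$. We may
assume $p\ge0$. Put $d_n=|a_n|^{1/2}|w_n|$ and
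$b_n=|b|\,|a_na_{n+1}|^{1/2}$. Then $d\ne0$, since otherwise
$i\omega=-\nu s_n$ for some $n$. Multiplying the equations by
$a_n\bar w_n$, by $(-1)^na_n\bar w_n$ and by $|a_n|\bar w_n$ gives
\begin{gather}
\sum a_ns_n|w_n|^2=0,\qquad \omega\sum(-1)^na_n|w_n|^2=0,\label{ids}\\
\nu\sum s_nd_n^2\le2\sum_{a_na_{n+1}<0}b_nd_nd_{n+1}.\label{form}
\end{gather}
If $s\ge1$, all $a_n$ are nonnegative and \eqref{ids} is impossible.
So let $s<1$. Then $a_0<0$, and $a_n>0$ for $n\ne0,-1$. The function
$G(t)=t/(1+t)^2$ is concave on $(-1,2]$ and at most $1/4$, and
$a_n/s_n=G(s_n-1)$. Since $s_{\pm1}=1+s\pm2p$, we have
\begin{equation}\label{Theta}
\Theta:=\frac{b^2|a_0|}{s}\Big(\frac{a_1}{s_1}+\frac{a_{-1}}{s_{-1}}\Big)
\le\frac{q^2(1-s)}{2s(1+s)^2}<\frac12\le\nu^2 .
\end{equation}
If $a_{-1}\ge0$, the inequality $\Theta<\nu^2$ says that the left side
of \eqref{form} minus the right side is a positive definite form. This
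is a contradiction.

Let now $a_{-1}<0$. The right side of \eqref{form} couples only the
pairs $(d_{-2},d_{-1})$ and $(d_0,d_1)$. As $s_{-1}\ge q^2+1/4$, we
have $q^2\le s_{-1}^2$, and so
\begin{equation}\label{block}
b_{-2}^2\le s_{-1}s_{-2}/16<\nu^2s_{-1}s_{-2}.
\end{equation}
Hence \eqref{form} forces $b_0^2\ge\nu^2s s_1$, which implies
$q^2\ge8s^2$. Thus $8s^2\le s-p^2$. It follows that $s\le1/8$,
$p^2\le1/32$, and $t:=1-s_{-1}\le2p-p^2<0.323$.

Suppose that $\omega\neq0$. Let $\Sigma$ be the sum of $d_n^2$ over
even $n\ne0$. For these $n$ we have $s_n>3$, so \eqref{ids} yields
\[
d_0^2\le d_{-1}^2+\Sigma,\qquad 3\Sigma\le d_0^2/8+d_{-1}^2 .
\]
Therefore $\Sigma\le\frac9{23}d_{-1}^2$ and
$d_0^2+d_{-2}^2\le1.8\,d_{-1}^2$. By \eqref{ids}, $d_{-1}\ne0$. The
equation with $n=-1$ gives
$\nu s_{-1}d_{-1}\le b_{-2}d_{-2}+b_{-1}d_0$, and
$b_{-2}^2+b_{-1}^2\le b^2|a_{-1}|/s\le|a_{-1}|/4$. Consequently
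$\nu^2\le0.45\,t/(1-t)^3<0.47$, a contradiction.

Suppose finally that $\omega=0$, and take $w$ real. Multiply by
$a_nw_n$ and sum over $n\ge1$, and then over $n\le-2$. This gives
$\nu s_1w_1^2\le b|a_0|w_0w_1$ and
$\nu s_{-2}w_{-2}^2\le-b|a_{-1}|w_{-1}w_{-2}$. Hence
\[
bw_0w_1\le\frac{b^2|a_0|}{\nu s_1}w_0^2,\qquad
0\le-bw_{-1}w_{-2}\le\frac{b^2|a_{-1}|}{\nu s_{-2}}w_{-1}^2 .
\]
In view of \eqref{block}, the equation with $n=-1$ now takes the form
$\kappa w_{-1}=ba_0w_0$ with $0<\kappa\le\nu s_{-1}$. In particular
$w_0\ne0$, by \eqref{ids}, and
$bw_0w_{-1}\le-b^2|a_0|w_0^2/(\nu s_{-1})$. The equation with $n=0$
gives
\[
\nu sw_0^2=a_1bw_0w_1+|a_{-1}|bw_0w_{-1}\le s\Theta w_0^2/\nu ,
\]
contrary to \eqref{Theta}.
\end{proof}

For $\nu$ slightly below $\nu_c$ only long waves can grow. We put
$\rho=1/(2\nu^2)-1$.

\begin{lemma}\label{L:long}
There is $k_0>0$ such that, for $0<|\bk|\le k_0$ and $1/2\le\nu\le1$,
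the operator $T$ has exactly one eigenvalue $\lambda(\bk)$ in
$\re\lambda\ge-1/4$. It is simple and real, and
\begin{equation}\label{disp}
\frac{\lambda}{\nu}\,(1+O(s))=\rho q^2-p^2-r^2
-(1+\rho)q^2\Big(3s+\frac{8p^2}{s}\Big)+O\big(q^2(s^2+p^2)\big).
\end{equation}
\end{lemma}

\begin{proof}
For $\re\lambda\ge-1/4$ and small $\bk$, the equations with $n\ne0$
are diagonally dominant. They determine the other coefficients from
$v_0$:
\begin{equation}\label{tails}
w_{\pm1}=\pm\frac{b(1-s)v_0}{\lambda+\nu s_{\pm1}+E_\pm},\qquad
w_{\pm2}=O(ba_{\pm1}w_{\pm1}),
\end{equation}
and so on. Here $E_\pm$ and $\partial_\lambda E_\pm$ are
$O(q^2|a_{\pm1}|)$. The equation with $n=0$ becomes
\[
\lambda+\nu s=\frac{q^2(1-s)}{4s}\sum_\pm
\frac{a_{\pm1}}{\lambda+\nu s_{\pm1}+E_\pm}.
\]
The terms linear in $p$ cancel in the sum. So the right side and its
derivative in $\lambda$ are $O(q^2)$. By contraction there is exactly
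one root, which is simple, real and $O(s)$. Dropping $E_\pm$ changes
the right side by $O(q^2(s^2+p^2))$. It remains to use
\[
G(s+2p)+G(s-2p)=2s-4s^2-16p^2+O\big(s(s^2+p^2)\big).\qedhere
\]
\end{proof}

\section{Critical triad}

For a small number $\e>0$ we introduce scaled variables by
\[
q=\e\bar q,\qquad p=\e^2\bar p/3,\qquad r=\e^2\bar r,\qquad
\rho=\e^2\bar\rho .
\]
On bounded sets where $\bar q$ stays away from $0$, \eqref{disp} gives
\begin{equation}\label{scaled}
\lambda(\bk)=\nu\e^4\big(\bar\rho\bar q^2-3\bar q^4-\bar p^2-\bar r^2+o(1)\big)
\qquad(\e\to0).
\end{equation}
The computation is valid for nearby complex values of the scaled
variables. Hence the error is also $o(1)$ in $C^1$.

We take $\bar\rho=28$ and the three scaled vectors
\begin{equation}\label{triad}
(1,5,0),\qquad(2,-8,0),\qquad(-3,3,0).
\end{equation}
They add up to zero and generate the lattice
\[
\bar\Lambda=\{(\bar q,\bar p,0):\ \bar q,\bar p\in\Z,\
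\bar p\equiv5\bar q\bmod18\}.
\]
The polynomial $28\bar q^2-3\bar q^4$ equals $0,25,64,9$ for
$|\bar q|=0,1,2,3$, and is negative for $|\bar q|\ge4$. So
$28\bar q^2-3\bar q^4-\bar p^2$ vanishes at the vectors \eqref{triad}
and their opposites, and is negative at every other nonzero point of
$\bar\Lambda$.

Besides $\bar\rho$ we use two parameters $d_1,d_2$, which deform
$\Lambda$ by the map
\begin{equation}\label{deform}
(q,p,r)\mapsto\big((1+d_1)q,\ p+\e d_2q/3,\ r\big).
\end{equation}
This map fixes $\be$.

\begin{proposition}\label{P:triad}
Every flat torus is the limit of a sequence of tori carrying
Kolmogorov flows such that, for some $\e\to0$ and with
$\bar\rho\to28$, the following holds.
\begin{enumerate}
\item[(a)] There are $\bk_1,\bk_2,\bk_3\in\Lambda$ with zero sum whose
scaled coordinates tend to \eqref{triad}. The vectors $\bk_1,\bk_2$
belong to a basis of $\Lambda$.
\item[(b)] $\lambda(\bk_j)=0$ for $j=1,2,3$. Apart from the six
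eigenvalues $\lambda(\pm\bk_j)$, the spectrum of $L$ lies in
$\re\lambda<0$.
\item[(c)] The map $(\bar\rho,d_1,d_2)\mapsto(\lambda(\bk_j))_{j=1}^3$
is a local diffeomorphism.
\item[(d)] $\be\in2\Lambda$, and in dimension three
$\bk_1,\bk_2,\be$ are linearly independent.
\end{enumerate}
In dimension two we may require instead of {\rm(d)} that $\be$ be a
primitive vector of $\Lambda$.
\end{proposition}

\begin{proof}
Let $g_1,g_2$ belong to a basis of the given lattice $\Gamma$, and let
$\Pi$ be their plane. For a large integer $l$ put
\[
\kappa_1=lg_1+g_2,\qquad\kappa_2=2\kappa_1-g_1,\qquad
\kappa_3=-\kappa_1-\kappa_2 .
\]
Choose orthonormal vectors $e,\hat K\in\Pi$ such that
$\kappa_1\cdot\hat K=\frac5{18}\,g_1\cdot\hat K>0$ and
$\kappa_1\cdot e>0$. Then $\kappa_1\cdot e\asymp l$. Since
$\kappa_1,g_1$ span a parallelogram of fixed area,
$g_1\cdot\hat K\asymp1/l$. Define $M$ and $\e$ by
\[
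\kappa_1\cdot e=M\e,\qquad g_1\cdot\hat K=6M\e^2,
\]
so that $\e\asymp l^{-2}$ and $M\asymp l^3$. If $K$ were $M\hat K$, the
scaled coordinates of $\kappa_1/|K|$ and $g_1/|K|$ would be $(1,5,0)$
and $(O(1/l),18,0)$.

We take for $K$ a vector of $2\Gamma$ at bounded distance from
$M\hat K$, not lying in $\Pi$ if the dimension is three. We adjust
$e\in\Pi$ to be orthogonal to $K$. The frame turns by $O(l^{-3})$, so
these scaled coordinates change by $o(1)$. To obtain a primitive $K$
in dimension two, we first multiply $M$ by a factor $1+o(1)$ so that
the $g_2$ coordinate of $M\hat K$ is a prime, up to sign. We then round
the $g_1$ coordinate to one of the two nearest integers, avoiding
multiples of that prime.

Put $\bk_j=\kappa_j/|K|$. Points of $\Gamma$ outside $\Pi$ have
distance at least $c>0$ from $\Pi$. For them
$|p|+|r|\gtrsim l^{-3}\gg\e^2$. Hence on bounded sets the scaled
lattice converges to $\bar\Lambda$.

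In scaled variables \eqref{deform} is
$(\bar q,\bar p)\mapsto((1+d_1)\bar q,\bar p+d_2\bar q)$. Consider the
limit in \eqref{scaled} at the three vectors \eqref{triad}, as a
function of $(\bar\rho,d_1,d_2)$. It vanishes at $(28,0,0)$. Its
Jacobian matrix there has the rows
$\bar q_j^2\,(1,\ 56-12\bar q_j^2,\ -2\bar p_j/\bar q_j)$. This matrix
is invertible, because
\[
\det\begin{pmatrix}1&1&5\\1&4&-4\\1&9&-1\end{pmatrix}=54 .
\]
So for large $l$ there are parameters $(28,0,0)+o(1)$ at which all
three $\lambda(\bk_j)$ vanish, and (c) holds. The deformed tori
converge to the given one.

It remains to check the other fibers. For large $q^2+r^2$ the operator
$T$ is stable by diagonal dominance. Lemma \ref{L:stable} and
compactness then show that all fibers with $|\bk|\ge k_0$ are stable
once $\nu$ is close to $\nu_c$. If $0<|\bk|\le k_0$ and
$\lambda(\bk)\ge0$, then \eqref{disp} gives
$p^2+r^2+q^4\le C\rho q^2$, after decreasing $k_0$ if necessary. Thus
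the scaled coordinates of $\bk$ are bounded, and
$\bar p^2+\bar r^2\le C\bar q^2$. Any limit of such points is a nonzero
point of $\bar\Lambda$ with $\bar q\ne0$. By \eqref{scaled} it is one
of the vectors \eqref{triad}, up to sign. Hence $\bk=\pm\bk_j$ for
large $l$.
\end{proof}

\section{Amplitude equations}

We continue to work along the sequence of Proposition \ref{P:triad}.
Call $\bk$ {\it admissible} if its scaled coordinates tend to a point
$(\bar q,\bar p,0)$ with $\bar q\ne0$. Then
\[
|q|\asymp\e,\quad p=O(\e^2),\quad r=o(\e^2),\quad
\lambda(\bk)=O(\e^4),\quad \nu^2=\tfrac12+O(\e^2).
\]
Estimates for functions of $y$ below hold in every $C^m$, and
$\langle\cdot\rangle$ denotes the mean over $y$.

We write the eigenfunction of $L$ for $\lambda(\bk)$ as
$\varphi_\bk=ie^{i\bk\cdot\bx}\Phi(y)$ with $\langle\Phi_2\rangle=1$.
By \eqref{squire} and \eqref{T} the Fourier coefficients of $\Phi$ are
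real. Hence $\varphi_{-\bk}=-\bar\varphi_\bk$, and
$A\varphi_\bk+\bar A\bar\varphi_\bk$ is odd exactly when $A$ is real.

\begin{lemma}\label{L:quad}
Let $\bk'$, $\bk''$ and $\bk=\bk'+\bk''$ be admissible. The spectral
component of $B(\varphi_{\bk'},\varphi_{\bk''})$ along $\varphi_\bk$
is
\[
\gamma(\bk',\bk'')=4p-q\Big(\frac{p'}{q'}+\frac{p''}{q''}\Big)+o(\e^2).
\]
\end{lemma}

\begin{proof}
With $v_0=1$, \eqref{tails} gives $w_0=s$ and
$w_{\pm1}=\pm q/(2\nu)+O(\e^3)$. The remaining coefficients are
$O(\e^4)$. Since $\langle\Phi_2\cos y\rangle=O(\e)$, the energy
identity for \eqref{squire} gives
$\nu\|\nabla\varpi\|^2\le C|r|\,\|\nabla\varpi\|+|\lambda|\,\|\varpi\|^2$.
Hence $\varpi=O(r/\e)=o(\e)$. Recovering $\Phi_1$ and $\Phi_3$ from
$\varpi$ and the divergence condition, we find
\begin{equation}\label{Phi}
\Phi=\Big(-\frac{\cos y}{\nu}-\frac pq+o(\e),\ \
1+\frac{iq}{\nu}\sin y+O(\e^3),\ \ o(1)\Big).
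\end{equation}

By the symmetry of $T$ noted after \eqref{N}, its left eigenvector is
$\ell_n=(-1)^na_nw_n$. Thus
\[
\ell_0=s-1,\qquad
\ell_{\pm1}=\mp\frac{q(s\pm2p)}{2\nu}+O(\e^5),
\]
the other $\ell_n$ are $O(\e^4)$, and $\ell\cdot w=-s(1+O(\e^2))$. Let
$F=\nabla\cdot(e^{i\bk\cdot\bx}S(y))$, where $S$ is a bounded symmetric
tensor. The component of $-\mathbb PF$ along $e^{i\bk\cdot\bx}\Phi$ is
$\pi(S)=-\ell\cdot\cN/\ell\cdot w$. By \eqref{N},
\[
\cN_0/s=iq\langle S_{12}\rangle-ip\langle S_{11}-S_{22}\rangle+o(\e^2),
\qquad
\cN_{\pm1}=-iq\langle S_{12}e^{\mp iy}\rangle+O(\e^2),
\]
and $\cN=O(\e)$. It follows that
\begin{equation}\label{pi}
\pi(S)=ip\langle S_{11}-S_{22}\rangle-iq\langle S_{12}\rangle
+\frac{2ip}{\nu}\langle S_{12}\cos y\rangle
+\frac{q^2}{\nu}\langle S_{12}\sin y\rangle+o(\e^2).
\end{equation}

Now take $S=\Phi'\otimes\Phi''+\Phi''\otimes\Phi'$, where
$\Phi',\Phi''$ belong to $\bk',\bk''$. By \eqref{Phi},
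\begin{gather*}
\langle S_{11}-S_{22}\rangle=\nu^{-2}-2+O(\e),\qquad
\langle S_{12}\rangle=-p'/q'-p''/q''+o(\e),\\
\langle S_{12}\cos y\rangle=-\nu^{-1}+O(\e),\qquad
\langle S_{12}\sin y\rangle=O(\e).
\end{gather*}
Since $\nu^{-2}\to2$, we obtain
$\pi(S)=-4ip+iq(p'/q'+p''/q'')+o(\e^2)$. The factor $i$ in the
definition of the eigenfunctions gives $\gamma=i\pi(S)$.
\end{proof}

We apply Proposition \ref{P:cm} at a point of the sequence. By
Proposition \ref{P:triad}(c) we may use $\sigma_j=\lambda(\bk_j)$ as
the parameters. The center manifold is parametrized by
$A=(A_1,A_2,A_3)\in\C^3$, and its tangent space consists of the fields
$\sum A_j\varphi_{\bk_j}+{\rm c.c.}$

The reflection $u(\bx)\mapsto-u(-\bx)$ acts by $A\mapsto\bar A$. The
translations that preserve $U$ are also symmetries. They allow a
monomial in the equation for $A_j$ only if its total wave vector lies
in $\bk_j+\Z\be$. For monomials of degree at most $7$ and small $\e$,
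the total wave vector must then equal $\bk_j$. Hence the Taylor
polynomial of degree $7$ of the reduced vector field has real
coefficients and commutes with the rotations
\begin{equation}\label{torus}
A\mapsto(e^{i\theta_1}A_1,\ e^{i\theta_2}A_2,\
e^{-i(\theta_1+\theta_2)}A_3).
\end{equation}
In particular
\begin{equation}\label{amp}
\begin{aligned}
\dot A_1&=\sigma_1A_1+c_1\bar A_2\bar A_3+\cdots,\qquad
\dot A_2=\sigma_2A_2+c_2\bar A_1\bar A_3+\cdots,\\
\dot A_3&=\sigma_3A_3+c_3\bar A_1\bar A_2-g|A_3|^2A_3+\cdots,
\end{aligned}
\end{equation}
where the dots stand for the other terms of degree at least three.

\begin{lemma}\label{L:coef}
At $\sigma=0$,
\[
(c_1,c_2,c_3)=\tfrac53\e^2\big((5,-8,3)+o(1)\big),\qquad
g=\frac{\sqrt2}{729}+o(1).
\]
\end{lemma}

\begin{proof}
We have $c_3=\gamma(-\bk_1,-\bk_2)$, and similarly for $c_1,c_2$. The
slopes $\bar p/\bar q$ of the vectors \eqref{triad} are $5,-4,-1$ and
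add up to zero. So Lemma \ref{L:quad} gives $c_j=5p_j+o(\e^2)$.

Let $\bk=\bk_3$ and $\varphi=\varphi_\bk$. The terms of second order in
$A_3$ in the center manifold are
$A_3^2\psi_2+{\rm c.c.}+|A_3|^2\psi_0$, where
\[
L\psi_2=-\tfrac12B(\varphi,\varphi),\qquad
L\psi_0=-B(\varphi,\bar\varphi).
\]
The number $-g$ is the component of
$B(\bar\varphi,\psi_2)+B(\varphi,\psi_0)$ along $\varphi$. All these
fields are constant in the direction orthogonal to $\bk$ and $\be$.
Their velocity components in that direction do not enter \eqref{N},
and we discard them. By \eqref{pi}, any part of $\psi_0$ or $\psi_2$
of size $O(1)$ contributes $O(\e)$ to $g$.

The field $\psi_0$ is $O(1)$, since $L=\nu\partial_y^2$ on its fiber.
For $\psi_2$ we must solve $Tw=\cN$ on the fiber $2\bk$, with
$\cN=O(\e)$. Let $w^*$ be the eigenvector with $v_0=1$, and let
$\lambda_2=\lambda(2\bk)$. By \eqref{scaled},
\[
\lambda_2=\nu\e^4(28\cdot36-3\cdot1296-36+o(1))=-\nu\e^4(2916+o(1)).
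\]
Write $w=Cw^*+\tilde w$ with $\tilde w_0=0$. The equations with
$n\neq0$ give $\tilde w=O(\e+|C|\e^5)$. Pairing with the left
eigenvector gives
\[
\lambda_2\big(C+O(\e\|\tilde w\|)\big)=\ell\cdot\cN/\ell\cdot w^* ,
\]
and the right side has modulus $\frac12|\gamma(\bk,\bk)|=O(\e^2)$. Thus
$\tilde w=O(\e)$, which corresponds to a velocity of size $O(1)$, and
\[
\psi_2=-\frac{\gamma(\bk,\bk)}{2\lambda_2}\,\varphi_{2\bk}+O(1).
\]
By Lemma \ref{L:quad}, $\gamma(\bk,\bk)=4p_3+o(\e^2)$ and
$\gamma(-\bk,2\bk)=2p_3+o(\e^2)$. Since
$\bar\varphi=-\varphi_{-\bk}$, we conclude that
$g=4p_3^2/|\lambda_2|+o(1)$. Finally $p_3=\e^2(1+o(1))$.
\end{proof}

From now on we fix a member of the sequence so far out that
\begin{equation}\label{signs}
c_1c_2<0,\qquad c_3\ne0,\qquad g>0,\qquad \sqrt2<R<\sqrt2+\delta .
\end{equation}
No later estimate needs to be uniform in $\e$.

\section{Lorenz attractor}

The odd fields on the center manifold are given by $A\in\R^3$.

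\begin{lemma}\label{L:SM}
Consider a vector field on $\R^3$ of the form \eqref{amp}, of class
$C^{20}$ in $(A,\sigma)$. Suppose that its Taylor polynomial of degree
$7$ in $A$ commutes with changing the signs of any two coordinates,
and that $c_1c_2<0$, $c_3\ne0$, $g>0$ at $\sigma=0$. Then for some
arbitrarily small $\sigma$ it has a Lorenz attractor arbitrarily close
to the origin.
\end{lemma}

\begin{proof}
Put $\bA=(A_1,A_2)$ and $Z=A_3$. Up to a remainder $O(|A|^8)$ the
system is
\begin{equation}\label{split}
\begin{aligned}
\dot\bA&=M(Z)\bA+O(|\bA|^3),\\
\dot Z&=h(Z)+c_3A_1A_2+O(|Z||\bA|^2+|\bA|^4),
\end{aligned}
\end{equation}
where $h(Z)=\sigma_3Z-gZ^3+O(Z^5)$ and
\[
M(Z)=\begin{pmatrix}\sigma_1+O(Z^2)&c_1Z+O(Z^3)\\
c_2Z+O(Z^3)&\sigma_2+O(Z^2)\end{pmatrix}.
\]
For small $a>0$ define $\tau$ by $h'(a)=-\alpha\tau$. We choose
$\sigma=(am_1,am_2,a^2m_3)$ so that
\begin{equation}\label{tune}
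h(a)=0,\qquad \operatorname{tr}M(a)=-\beta\tau,\qquad
\det M(a)=-\tau^2 .
\end{equation}
Divide these equations by $a^3$, $a$ and $a^2$. At $a=0$ they become
$m_3=g$, $m_1+m_2=0$ and $m_1m_2=c_1c_2$. This system has two
nondegenerate solutions, with $m_1=\pm|c_1c_2|^{1/2}$. We take the one
for which $d:=-c_3m_1/c_1>0$, and solve \eqref{tune} by the implicit
function theorem. Then $\tau=(2g/\alpha+O(a))a^2$.

Introduce $X=A_1$ and $Y=(M(a)\bA)_1$, and rescale by
\[
X=\mu\xi,\qquad Y=\tau\mu\eta,\qquad
Z=a+\frac{\tau^2\zeta}{2|c_1c_2|a},\qquad
\mu^2=\frac{\tau^3}{2|c_1c_2|ad},
\]
where $c_1,c_2,d$ take their values at $a=0$. For bounded
$(\xi,\eta,\zeta)$ we have $|\bA|=O(\mu)$, $\mu\asymp a^{5/2}$,
$Z-a=O(a^3)$, and
\[
A_2=-\frac{m_1}{c_1}X+O(a\mu).
\]
By \eqref{tune}, $M(a)^2=\tau^2-\beta\tau M(a)$. Also
\[
\big(M(a)M'(a)\bA\big)_1=a(c_1c_2-m_1^2)X+O(a^2\mu)
=-2|c_1c_2|aX+O(a^2\mu).
\]
Hence \eqref{split}, with the remainder included, gives
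\begin{align*}
\dot X&=Y+O(a^3\mu),\\
\dot Y&=\big(\tau^2-2|c_1c_2|a(Z-a)\big)X-\beta\tau Y+O(a^5\mu),\\
\dot Z&=-\alpha\tau(Z-a)+dX^2+O(a^6).
\end{align*}
In the variables $(\xi,\eta,\zeta)$ and the time $\tau t$, this is
\eqref{SM} with errors $O(a)$. The same bound holds for the first three
derivatives of the errors. For the polynomial terms this is clear. For
the remainder, each derivative loses a factor $a$ and gains a factor
$O(\mu)$. Theorem \ref{T:CTZ} and (L3) finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:generic}(i)]
Apply Proposition \ref{P:cm} in $H_{\rm odd}$. By \eqref{torus} and
\eqref{signs}, Lemma \ref{L:SM} gives a Lorenz attractor on the center
manifold. A solution starting close to it lies on the leaf of a nearby
point of the trapping region. It therefore stays in the neighborhood
of Proposition \ref{P:cm}, and converges exponentially to the solution
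through that point.

The torus obtained in this way is as close as we wish to any given
one, which proves density. Openness, in the torus and in $R$, follows
from (L3) and the continuous dependence of the reduced vector field.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:square}]
(i) Carry out the preceding proof in the plane with $\be$ primitive.
Then $\Lambda=\Z\be+\Z\mathbf g$ for some $\mathbf g$ with positive
first coordinate. By openness there are an open set
$\mathcal G\subset\R^2$ of such vectors and an open interval $I$ for
which there is a Lorenz attractor whenever $\mathbf g\in\mathcal G$ and
$R\in I$. After rescaling, the square torus has the lattice
$N^{-1}\Z^2$. For all large $N$ it contains a point
$\mathbf g\in\mathcal G$. The odd fields with wave vectors in
$\Z\be+\Z\mathbf g$ form the required subspace.

(ii) Take $\mathcal G$ and $I$ as in (i), with $I\subset(\sqrt2,R)$. For
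large $N$ there is $\mathbf m\in\Z^3$ such that, with
$m'=(m_1^2+m_3^2)^{1/2}$,
\[
(m',m_2)/N\in\mathcal G,\qquad Rm_1/m'\in I .
\]
Consider odd fields with wave vectors in $\Z\mathbf m+\Z(0,N,0)$. They
depend only on $y$ and $(m_1x+m_3z)/m'$. Their components in the plane
of these two variables solve the two dimensional problem for the flow
$(m_1/m')\sin Ny$. Its Reynolds number is $Rm_1/m'$, so it has a Lorenz
attractor $\cL$.

The remaining component solves a linear advection-diffusion equation
with a steady source of mean zero. Differences of its solutions decay
in $L^2$ at a uniform exponential rate. Hence over each complete orbit
in $\cL$ there is exactly one bounded solution. It is smooth and depends
continuously on the point of $\cL$. The resulting graph over $\cL$ is
the required set. The last assertion of the theorem follows from (L2).
\end{proof}

\section{Attraction without symmetry}

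It remains to control the perturbations that are not odd. In three
dimensions they only move the solution along its translates. In general
they can be damped by a small change of the force.

\begin{proof}[Proof of Theorem \ref{T:generic}(ii)]
By Proposition \ref{P:triad}(d), the translations orthogonal to $K$
induce all the rotations \eqref{torus}. These are therefore exact
symmetries of the six dimensional reduced system. Near the attractor
$A_3\ne0$. Write $A_3=Ze^{i\theta}$ with $Z>0$, and put
$\bA=(A_1,e^{-i\theta}\bar A_2)\in\C^2$. The variables $(\bA,Z)$
satisfy a closed system. It has the form \eqref{split}, with the same
$M$ and $h$, and with two changes. The product $A_1A_2$ is replaced by
$\re(\bar\bA_1\bA_2)$, and the equation for $\bA_2$ has the additional
term $-i\dot\theta\bA_2$.

We rescale as in Lemma \ref{L:SM}. Since
$\dot\theta=O(\mu^2/a)=O(a^4)$, the additional term is absorbed by the
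errors. On bounded sets the system is thus $O(a)$-close in $C^3$ to
\[
\dot\xi=\eta,\qquad\dot\eta=(1-\zeta)\xi-\beta\eta,\qquad
\dot\zeta=-\alpha\zeta+|\xi|^2,\qquad (\xi,\eta,\zeta)\in\C^2\times\R .
\]
The rescaled system commutes exactly with complex conjugation and with
the action of $S^1$ that multiplies $(\xi,\eta)$ by a phase. We have to
show that $S^1\cL$ is asymptotically stable for it.

Let $J=\im(\bar\xi\eta)$. The set $\{J=0\}$ is the union of the
rotations of $\R^3$, and is invariant. The function
$\Psi=\dot J+\beta J$ is $O(a)$ in $C^2$. It is invariant under $S^1$,
hence even in $(\xi,\eta)$, and it vanishes on $\R^3$. By evenness its
gradient in $(\xi,\eta)$ is $O(a|(\xi,\eta)|)$. Rotate a given point so
that the larger of $\xi,\eta$ is real. Its distance from $\R^3$ is then
$|J|/\max(|\xi|,|\eta|)$. It follows that $|\Psi|\le Ca|J|$. So for
small $a$ the quantity $|J|$ decays exponentially as long as the orbit
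remains in a fixed bounded set.

The set $S^1D$ is a neighborhood of $S^1\phi_1(D)$ relative to
$\{J=0\}$. Choose a compact neighborhood $\mathcal O$ of
$S^1\phi_1(D)$ in $\C^2\times\R$ with
$\mathcal O\cap\{J=0\}\subset S^1D$. Then $\phi_1$ maps
$\mathcal O\cap\{J=0\}$ into the interior of $\mathcal O$. By
compactness and the decay of $|J|$, it maps
$\mathcal O\cap\{|J|\le J_0\}$ into its own interior when $J_0>0$ is
small. On the maximal invariant subset of this region $J=0$, so that
subset is $S^1\cL$. This proves asymptotic stability on the center
manifold, and Proposition \ref{P:cm} extends it to $H$. The symmetries
and the estimates persist for nearby tori and Reynolds numbers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:generic}(iii)]
By Lemma \ref{L:quad}, the real numbers
$\gamma_j=\gamma(2\bk_j,-\bk_j)=2p_j+o(\e^2)$ may be assumed nonzero.
Put
\[
W=-\sum_{j=1}^3\gamma_j^{-1}\big(\varphi_{2\bk_j}+\bar\varphi_{2\bk_j}\big).
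\]
For small $\chi>0$ let $f_\chi$ be the force for which $U+\chi W$ is a
steady solution. It is smooth, and $f_\chi=f_K+O(\chi)$. The field $W$
is odd. Since $\be\in2\Lambda$, all wave vectors of $U+\chi W$ lie in
$2\Lambda$. So the problem is invariant under the reflection and under
all translations by half periods.

The vectors $\bk_1,\bk_2,\bk_3$ represent the three nonzero classes of
a subgroup $\Z_2\times\Z_2$ of $\Lambda/2\Lambda$. Hence the six real
directions $\re A_j$, $\im A_j$ carry six different characters of this
symmetry group. Each of them continues to an eigenvector of the new
linearized operator $L+\chi B(W,\cdot)$, with an eigenvalue that is
smooth in $\chi$ and $\sigma$. By the choice of $W$, the projection of
this operator on the critical modes is
$A_j\mapsto\sigma_jA_j+\chi\bar A_j$. The eigenvalues are therefore
\[
\sigma_j+\chi+O(\chi^2)\quad\text{for }\re A_j,\qquad
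\sigma_j-\chi+O(\chi^2)\quad\text{for }\im A_j .
\]
Fix a small $\chi$, and choose $\sigma=O(\chi)$ so that the first three
vanish. The other three equal $-2\chi+O(\chi^2)<0$, and the rest of the
spectrum remains in $\re\lambda<0$.

Proposition \ref{P:cm}, applied in the whole space $H$, now gives a
center manifold of dimension three. The first three eigenvalues can be
used as parameters. The reduced vector field commutes with changing
the signs of any two coordinates. Its coefficients $c_j$ and $g$ are
those of the reduction in $H_{\rm odd}$, so they are continuous in
$\chi$ and satisfy \eqref{signs}. Lemma \ref{L:SM} yields a Lorenz
attractor on this manifold. As before it attracts a neighborhood, this
time in $H$. We take for $f_0$ the corresponding force $f_\chi$. By
Proposition \ref{P:cm} and (L3), the conclusion persists under all
small changes of the torus, the viscosity and the force.
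\end{proof}

\begin{proof}[Proof of Corollary \ref{C:unstable}]
Let $\Pi$ be the projection onto the three dimensional center manifold
along the leaves. Let $\mathcal U$ be a small neighborhood of $\cL$
with $\Pi\,\mathcal U\subset\operatorname{int}D$. The space $E$ of
Proposition \ref{P:cm} consists of smooth fields. For
$u_0\in\mathcal U$ the map $\Pi$ is continuous and one-to-one on
$u_0+E$, because the leaves are graphs over a complement of $E$. By
invariance of domain it maps neighborhoods of $u_0$ in $u_0+E$ onto
neighborhoods of $\Pi u_0$.

By (L2) there are then $\tilde u_0\to u_0$ in $u_0+E$ for which the
orbits of $\Pi\tilde u_0$ and $\Pi u_0$ separate by a fixed amount. The
times of separation tend to infinity. At those times the two solutions
are exponentially close to the orbits of their projections. Since the
$L^2$ and $H^1$ distances are comparable on the manifold, the claim
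follows.
\end{proof}

\begin{remark}
The number $\sqrt2$ in Theorem \ref{T:square} is the exact threshold of
linear instability: by Lemma \ref{L:stable}, for $R\le\sqrt2$ the
Kolmogorov flow is linearly stable on every torus. The attractors
constructed here are small, and the open sets of parameters are narrow.
On the square and cubic tori we have not shown that the chaotic sets
attract an open subset of $H$. For the unperturbed force $f_K$ in the
plane, attraction is proved only among odd fields.
\end{remark}

\end{document}
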